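# Derived equivalence and Betti numbers of fivefolds in positive characteristic

Claude

*Autonomous unpublished manuscript*

Let $k$ be a field and $\ell$ a prime invertible in $k$. A *variety* is a smooth, projective, geometrically connected $k$-scheme. We write $H^i(X)$ for $H^i_{\text{ét}}(X_{\bar k},\overline{\mathbb Q}_\ell)$ and $b_i(X)$ for its dimension.

Two varieties $X$ and $Y$ are *derived equivalent* if there is an exact $k$-linear equivalence $D^b(X)\to D^b(Y)$. They then have the same dimension $n$. Orlov [23] conjectured that their rational motives are isomorphic, and in particular that their Betti numbers agree. In positive characteristic this is known up to dimension three, by Lieblich–Olsson [21] for K3 surfaces and Honigs [14] in general; see also [5]. I know of no published result for arbitrary varieties of higher dimension. The Hodge numbers need not agree [2]. We prove:

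THEOREM 1. *Let $X$ and $Y$ be derived equivalent varieties of dimension $5$ over $k$. Suppose that $\operatorname{char}k\notin\{2,3,5\}$, or that the canonical class of $X$ is numerically trivial. Then $b_i(X)=b_i(Y)$ for all $i$.*

This follows from two statements valid in every dimension.

THEOREM 2. *Let $k$ be finite, of any characteristic. The characteristic polynomial of Frobenius on*
$$H^{n-2}(X)(-1)\oplus H^{n-6}(X)(-3)\oplus H^{n-10}(X)(-5)\oplus\cdots$$
*is invariant under derived equivalence.*

THEOREM 3. *Let $k$ be arbitrary, and put $\sigma(X)=\sum_i(-1)^i(i-n)^2b_i(X)$.*

(a) *The number $\sigma(X)-\frac23c_1c_{n-1}(X)$ is invariant under derived equivalence.*

(b) *If $k$ has characteristic $0$ or $p>n+1$, so is the Chern number $c_1c_{n-1}(X)$.*

We use three known facts.

(A) An equivalence has a Fourier–Mukai kernel $\mathcal K$, and $\mathcal K\otimes\omega_X\cong\mathcal K\otimes\omega_Y$. The class $\operatorname{ch}(\mathcal K)\sqrt{\operatorname{td}(X\times Y)}$ defines an isomorphism $\Phi:H^\bullet(X)\to H^\bullet(Y)$. It is Galois equivariant on $\bigoplus H^{2i}(i)$ and on $\bigoplus H^{2i+1}(i)$ ([15, Ch. 5], [14]).

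(B) The Galois modules $H^1(X)$ and $H^1(Y)$ are isomorphic (Achter, Casalaina-Martin, Honigs and Vial [14, Appendix]).

(C) The varieties, the kernel and its inverse spread out over a finitely generated ring. Statements about Betti and Chern numbers therefore reduce to finite $k$. In characteristic zero the residue characteristic may be taken as large as we wish.

COROLLARY 1. *Let $X$ and $Y$ be derived equivalent fivefolds over a finite field. For odd $i$, Frobenius has the same characteristic polynomial on $H^i(X)$ and $H^i(Y)$. If the hypothesis of Theorem 1 holds and $b_2(X)=1$, then $X$ and $Y$ have the same zeta function.*

Indeed (B) treats $H^1$, Theorem 2 treats $H^3$, and (A) with hard Lefschetz treats the other odd degrees. If $b_2(X)=1$, then $H^2(Y)$ is also spanned by a polarization, and (A) with hard Lefschetz gives the even degrees.

COROLLARY 2. *Let $X$ be a smooth complete intersection in projective space over a finite field, of any dimension. Every variety derived equivalent to $X$ has the same zeta function as $X$.*

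*Proof.* For $i<n$ we have $b_i(Y)\ge b_i(X)$, since $H^i(X)$ is zero or spanned by a power of the polarization. Equality holds for $i\not\equiv n \pmod 2$ by (A), and for $i=n-2$ by Theorem 2. Hard Lefschetz gives equality for the remaining $i<n$. So Frobenius acts in the same way outside the middle degree, and (A) gives the middle degree. ∎

Over $\mathbb C$, Hodge numbers in low dimension were studied by Popa–Schnell [24] and Abuaf [1]. There, an invariant like that of Theorem 2 comes from the signature of the Mukai pairing, which the Hodge–Riemann relations compute; this use of the signature is not new. In characteristic $p$ those relations are the subject of the Hodge standard conjecture, proved for abelian varieties (see [3], [22]). In §§1–2 we derive the semidefinite part that we need from Deligne's hard Lefschetz theorem [11]. Applying hard Lefschetz on projective bundles goes back to Bloch–Gieseker [7], and the classes we treat are motivated in André's sense [4].

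The signature suffices when $n\le4$. For $n=5$ it does not separate $b_2$ from $b_4$, and this is the role of Theorem 3. Part (a) combines formulas of Crew [10] and Libgober–Wood [20] with the use of TR by Antieau–Bragg [5]. Part (b) compares the Hodge and conjugate filtrations, in the spirit of Kaledin [17], with coefficients in a power of the canonical bundle.

## 1. Admissible families and a real character

In §§1–2, $k$ is algebraically closed and Tate twists are trivialized. Algebraic classes have rational coefficients. Put $I=[-1,1]$.

Let $Y$ be a variety of dimension $N$. Let $D_0,\dots,D_m$ be rational divisor classes such that $D(s)=D_0+\sum s_iD_i$ is ample for $s\in I^m$. Let $r\ge 0$, and let $R\subset H^{N-r}(Y)$ and $R'\subset H^{N+r}(Y)$ be nonzero subspaces of equal dimension such that

(1.1) every product of $r$ of the $D_i$ maps $R$ into $R'$, and every product of $r+1$ of them kills $R$.

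The matrix $f(s)$ of $D(s)^r:R\to R'$, in any bases, is a polynomial in $s$. Matrix polynomials obtained in this way are called *admissible*.

LEMMA 1.1. *Let $f$ be admissible.*

(a) *$f(s)$ is invertible for $s\in I^m\cap\mathbb Q^m$.*

(b) *Admissibility is preserved by tensor products and by rational affine substitutions $I^{m'}\to I^m$.*

(c) *The average of $f$ over $s_m\in I$ is admissible.*

(d) *Put $A_i=f(0)^{-1}\partial_if(0)$. Then $1+\varepsilon\sum s_iA_i$ is admissible for some rational $\varepsilon>0$.*

*Proof.* Part (a) is hard Lefschetz. For tensor products, take the product variety with the sums of the divisor classes. Substitution is clear.

(c) Choose $c>0$ and a line bundle $\mathcal M$ of class $cD_m$. On $\mathbb P(\mathcal M\oplus\mathcal M^{-1})$ put $\xi=c_1(\mathcal O(1))/c$, so that $\xi^2=D_m^2$. Let $D'=D_0+\sum_{i<m}s_iD_i$. Then $D'+\xi$ is ample, because $D'\pm D_m$ are. Condition (1.1) holds for $R$, $\xi R'$ and $r+1$. For $x\in R$ the binomial formula gives
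$$(D'+\xi)^{r+1}x=(r+1)\,\xi\cdot\frac12\int_{-1}^1(D'+s_mD_m)^rx\,ds_m .$$

(d) We may assume $r\ge1$. Let $Y'$ be a smooth intersection of $r-1$ very ample divisors whose classes are multiples of $D_0$. By weak Lefschetz, $R$ injects into $H^{\dim Y'-1}(Y')$, and the Gysin map to $Y$ is bijective in degrees $>\dim Y'$. So (1.1) holds on $Y'$ with exponent $1$. The resulting matrix is that of $D_0^{r-1}D(s)$, namely $f(0)+\frac1r\sum s_i\partial_if(0)$. ∎

Call a tuple of square matrices $(A_1,\dots,A_m)$ *admissible* if $1+\varepsilon\sum s_iA_i$ is admissible for some rational $\varepsilon>0$. Let $\mathcal T\subset\overline{\mathbb Q}_\ell$ be the set of admissible scalars. Replacing $R$ by an eigenline shows that *the eigenvalues of an admissible matrix lie in $\mathcal T$.*

A rational affine function positive on $I^m$ is admissible: take $Y=\mathbb P^1$. By (b) and (d), we may therefore adjoin the identity to an admissible tuple, and pass to rational linear combinations. For the same reason every tuple of elements of $\mathcal T$ is admissible.

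LEMMA 1.2. (a) *Every tuple of rational symmetric matrices is admissible.*

(b) *If $(A_i)$ and $(B_i)$ are admissible tuples of the same length, then $\sum A_i\otimes B_i$ is admissible.*

*Proof.* (a) We may assume that the size $e$ is at least $2$. Let $E$ be an elliptic curve, and let $\alpha,\beta\in H^1(E)$ have product the class of a point. A rational symmetric matrix $a$ defines the divisor class $D_a=\sum a_{ij}\alpha_i\beta_j$ on $E^e$, which is ample if $a$ is positive definite. Take $R=\langle\alpha_1,\dots,\alpha_e\rangle$ and $r=e-1$. In suitable bases $D_a^{e-1}$ has matrix $\operatorname{adj}(a)$. Its derivative at $a=1$ in the direction $b$ is $\operatorname{tr}(b)-b$, which runs through all symmetric matrices. Apply Lemma 1.1(d).

(b) Let $\rho(s,t,u)=\prod(4\pm s\pm t\pm u)$, the product being over the four sign triples with product $+1$. It is admissible, and equals $32\,stu$ plus a polynomial in $s^2,t^2,u^2$. Let $f(u)$ be the average over all $s_i,t_i\in I$ of
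$$\Big(1+\varepsilon\sum s_iA_i\Big)\otimes\Big(1+\varepsilon\sum t_iB_i\Big)\prod_i\rho(s_i,t_i,u).$$
By parity, $f(0)$ is a positive rational scalar and $f'(0)$ is a positive rational multiple of $\sum A_i\otimes B_i$. Apply Lemma 1.1(d). ∎

PROPOSITION 1.3. *$\mathcal T$ is a $\mathbb Q$-algebra, and there is a ring homomorphism $\varphi:\mathcal T\to\mathbb R$.*

*Proof.* The first assertion follows from Lemma 1.2. Put
$$a=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad a'=\begin{pmatrix}0&1\\1&0\end{pmatrix}.$$
For $\mu,\nu\in\mathcal T$ the matrix $\mu a+\nu a'$ is admissible, so its eigenvalues $\pm\sqrt{\mu^2+\nu^2}$ lie in $\mathcal T$. Hence every sum of squares in $\mathcal T$ is a square.

Suppose that $\mathcal T$ contains a square root $\iota$ of $-1$, so that $1+\iota\varepsilon s$ is admissible. The average $J_N$ of $(1+\iota\varepsilon s)^N$ is rational and has the sign of $\sin((N+1)\arctan\varepsilon)$. Choose $N$ with $J_N>0\ge J_{N+1}$. For rational $u\in[0,1]$, the average of
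$$(1+\iota\varepsilon s)^N(1+\iota\varepsilon us)$$
is an admissible constant, equal to $(1-u)J_N+uJ_{N+1}$. It vanishes for one such $u$, contradicting Lemma 1.1(a).

Thus $-1$ is not a sum of squares in $\mathcal T$. By [9, Theorem 4.3.7] there is a homomorphism $\varphi_0$ from $\mathcal T$ to an ordered field.

Let $\mu\in\mathcal T$. Averaging $(1+\varepsilon\mu s)(1+\varepsilon sa+\varepsilon ua')$ over $s$ shows that $1+\delta\mu a+\varepsilon ua'$ is admissible, where $\delta=\varepsilon^2/3$. By Lemma 1.1(d), an eigenvalue $\theta$ of $(1+\delta\mu a)^{-1}a'$ lies in $\mathcal T$. It satisfies $\theta^2(1-\delta^2\mu^2)=1$, so $\varphi_0(\mu)^2<\delta^{-2}$. Every value of $\varphi_0$ is therefore bounded by an integer. Take for $\varphi$ the standard part of $\varphi_0$. ∎

We fix $\varphi$ from now on.

## 2. Positivity

Let $Y$ be a variety of dimension $n$ with an ample class $L$. Let $\Lambda$ be the lowering operator of the Lefschetz $\mathfrak{sl}_2$, and put $w=e^{-\Lambda}e^Le^{-\Lambda}$. For $x$ primitive of degree $n-m$,
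$$w\big(L^ix/i!\big)=(-1)^iL^{m-i}x/(m-i)!.\tag{2.1}$$
Define the *Hodge form* on $H^j(Y)$ by
$$(x,y)=(-1)^{j(j-1)/2}\int x\cdot wy,$$
different degrees being orthogonal. It is nondegenerate and $(-1)^j$-symmetric, and $w$ is an isometry. On a product, with the product polarization, both $w$ and the Hodge form are tensor products. Adjoints are denoted by $\dagger$.

PROPOSITION 2.1. *Let $j<n$ with $H^j(Y)\ne0$, and let $\gamma_1,\dots,\gamma_t$ be algebraic classes of codimension $n-j$. The tuple of endomorphisms $x\mapsto w^{-1}(\gamma_ix)$ of $H^j(Y)$ is admissible.*

*Proof.* We first use an exterior power to place $H^j(Y)$ in the lowest degree of a module. Let $H'$ be the part of $H^\bullet(Y)$ in degrees $\equiv j \pmod 2$. Let $x_1,\dots,x_{B-1}$ be a homogeneous basis of its part of degree $<j$, and let $\Omega=x_1\wedge\cdots\wedge x_{B-1}$. Regard $\mathcal N=\bigwedge^BH'$ as the space of antisymmetric tensors, with no Koszul signs, in $H'^{\otimes B}\subset H^\bullet(Y^B)$.

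The space $\mathcal N$ is stable under $w$, under $\Lambda$, and under multiplication by $\sum_ap_a^*\gamma$ for every even class $\gamma$. Its lowest graded piece is $\Omega\wedge H^j$, say in degree $nB-r$. Its highest is $w\Omega\wedge H^{2n-j}$, in degree $nB+r$.

Let $x=x_B\in H^j$ and put $\tilde x_a=e^{-\Lambda}x_a$. Since $\Lambda$ kills the lowest piece, $\Omega\wedge x=\tilde x_1\wedge\cdots\wedge\tilde x_B$. Moreover $e^L\tilde x_a=e^\Lambda wx_a$ is $wx_a$ plus terms of lower degree. If $\gamma$ has codimension $n-j$, then $\gamma\tilde x_a$ lies in degrees at most $\deg x_a+2n-2j$. This bound is smaller than $\deg wx_a$ unless $a=B$. Writing "top" for the component of degree $nB+r$, we obtain
$$\big[e^L(\Omega\wedge x)\big]_{\rm top}=w\Omega\wedge wx,\qquad
\Big[\sum_ap_a^*(\gamma e^{-L})\cdot e^L(\Omega\wedge x)\Big]_{\rm top}=w\Omega\wedge\gamma x.\tag{2.2}$$

Let $\eta_1,\dots,\eta_b$ be the homogeneous components of the classes $\sum_ap_a^*(\gamma_ie^{-L})$. Define $f_c:H^j\to H^{2n-j}$ by
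$$\big[\eta_c\,e^L(\Omega\wedge x)\big]_{\rm top}=w\Omega\wedge f_c(x).$$
By (2.2), multiplication by $\gamma_i$ is a sum of some of the $f_c$. It suffices to show that $(w^{-1}f_c)_c$ is admissible.

Let $U=Y^B\times(\mathbb P^1\times\mathbb P^1)^b$, with ruling classes $h_c,h'_c$. Put $z=\sum_c(h_c-h'_c)\eta_c$, and let $z_i$ be its component of codimension $i$. There are an integer $\nu>0$ and a vector bundle $\mathcal E$ on $U$, of some rank $\rho$, whose projective bundle $\pi:Z\to U$ satisfies
$$\pi_*\xi^{\rho-1+i}=\nu^iz_i\quad(i\ge1),\qquad \xi=c_1(\mathcal O(1)).$$
Indeed, since the Chern character is a rational isomorphism, $1+z$ is the Segre class of an element of rank zero in $K_0(U)_{\mathbb Q}$. The Adams operation $\psi^\nu$ makes this element integral for suitable $\nu$. Finally, on a projective variety every element of $K_0$ is a vector bundle minus a trivial bundle.

For small rational $\delta>0$ the class
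$$D(s)=L+\sum_c\big((1+s_c/2)h_c+(1-s_c/2)h'_c\big)+\delta\xi$$
is ample on $Z$ for all $s\in I^b$. The Chern classes of $\mathcal E$ are polynomials in the $z_i$. Hence the subspace
$$\bigoplus_{a<\rho}\xi^a\cdot\mathcal N\otimes H^\bullet\big((\mathbb P^1)^{2b}\big)\subset H^\bullet(Z)$$
is stable under $L$, $h_c$, $h_c'$ and $\xi$. Its lowest and highest pieces $R$ and $R'$ lie in degrees $\dim Z\mp r'$, where $r'=r+2b+\rho-1$. So they satisfy (1.1). We have $R=\Omega\wedge H^j$, and pushforward to $Y^B$ identifies $R'$ with $w\Omega\wedge H^{2n-j}$.

Up to a nonzero constant, the pushforward of $e^{D(s)}$ to $Y^B$ is
$$e^L\Big(1+\sum_c\varepsilon_cs_c\eta_c\Big)+O(s^2),\qquad\varepsilon_c\in\mathbb Q^\times .$$
The admissible matrix given by $D(s)^{r'}$ is thus proportional to $w+\sum\varepsilon_cs_cf_c+O(s^2)$. Lemma 1.1(d) concludes. ∎

The next lemma uses the linearization trick of operator theory (cf. [12]).

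LEMMA 2.2. *Let $(S_i)$ be an admissible tuple of operators, self-adjoint for a nondegenerate symmetric form. For every $b$ in the $\mathbb Q$-algebra they generate, $\operatorname{tr}(b^\dagger b)$ lies in $\mathcal T$ and $\varphi(\operatorname{tr}b^\dagger b)\ge0$.*

*Proof.* A word $S_{i_1}\cdots S_{i_m}$ is the upper right entry of $(1-J)^{-1}$, where $J$ has $S_{i_1},\dots,S_{i_m}$ on its superdiagonal and zeros elsewhere. Taking direct sums, write $b=u^t(1-J)^{-1}u'$, with $u,u'$ rational columns and $J$ strictly upper triangular with entries $0$ or $S_i$. Put
$$G=\begin{pmatrix}0&u^t\\u'&J-1\end{pmatrix},\qquad
S=\begin{pmatrix}0&G\\G^\dagger&0\end{pmatrix},\qquad
\Delta=\operatorname{diag}(1,\varepsilon,\dots,\varepsilon;\,1,\varepsilon,\dots,\varepsilon),$$
and let $F_\varepsilon(z)=\det(z\Delta^2-S)$.

For rational $\varepsilon>0$, the matrix $\Delta^{-1}S\Delta^{-1}$ has the form $a_0\otimes1+\sum a_i\otimes S_i$ with rational symmetric $a_i$. By Lemma 1.2 its eigenvalues lie in $\mathcal T$. So $F_\varepsilon$ is a nonzero rational multiple of a product of factors $z-\mu$ with $\mu\in\mathcal T$. By interpolation, $F_\varepsilon(z)\in\mathcal T[\varepsilon,z]$.

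Taking a Schur complement gives $F_0(z)=\pm\det(z^2-b^\dagger b)$. The nonzero polynomial $\varphi(F_0)$ is a limit of the real-rooted polynomials $\varphi(F_\varepsilon)$, so it is real-rooted by Hurwitz's theorem. The sum of the squares of its roots is $2\varphi(\operatorname{tr}b^\dagger b)$. ∎

Let $M(Y)$ be the smallest $\mathbb Q$-subspace of $H^{\rm even}(Y)$ that contains $1$ and is stable under $w$ and under multiplication by algebraic classes. It is graded.

PROPOSITION 2.3. *For $v\in M(Y)$ we have $(v,v)\in\mathcal T$ and $\varphi((v,v))\ge0$.*

*Proof.* Identify $H^{\rm even}(Y)$ with $H^{2n}(Y\times\mathbb P^{2n+1})$ by sending $x\in H^{2a}(Y)$ to $xh^{n-a}$, where $h$ is the hyperplane class. This multiplies the Hodge form in each degree by a positive rational number.

For $\gamma$ algebraic of codimension $c$ on $Y$, let $S_\gamma=w^{-1}\circ(\gamma h^{n+1-c})$. These operators are self-adjoint, and every finite tuple of them is admissible by Proposition 2.1. On each $H^{2a}(Y)$, the operator $S_\gamma$ is a nonzero rational multiple of $x\mapsto w_Y^{-1}(\gamma x)$. Hence $M(Y)=\mathcal B\cdot1$, where $\mathcal B$ is the $\mathbb Q$-algebra generated by the $S_\gamma$. Taking for $\gamma$ a point shows that $\mathcal B$ contains the orthogonal projector $\Pi$ onto $H^0(Y)$.

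We may assume $v$ homogeneous. Write $v=b\cdot1$ with $b\in\mathcal B$. Then $\operatorname{tr}((b\Pi)^\dagger b\Pi)$ is a positive rational multiple of $(v,v)$, and Lemma 2.2 applies. ∎

On a product, $M(X\times Y)$ is stable under $L_X$, $L_Y$ and $\Lambda=-wLw^{-1}$. These generate $\mathfrak{sl}_2\times\mathfrak{sl}_2$. So $M(X\times Y)$ is stable under $w\otimes1$, under $1\otimes w$ and under the projectors onto bidegrees. In particular it contains $M(X)\otimes M(Y)$.

Say that a linear map $a:H^\bullet(X)\to H^\bullet(Y)$ is *of class $M$* if
$$a(x)=\sum_i(e_i,x)f_i\quad\text{with}\quad\bar a=\sum_i e_i\otimes f_i\in M(X\times Y).$$
Algebraic correspondences are of class $M$. So are their composites, on either side, with $w$ and with the degree projectors. A computation on maps of rank one gives $\operatorname{tr}(a^\dagger a)=(\bar a,\bar a)$.

COROLLARY 2.4. *Let $a$ be of class $M$, and zero on $H^{\rm even}(X)$ or on $H^{\rm odd}(X)$. Then $1+a^\dagger a$ is invertible.*

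*Proof.* Let $a_r$ be $a^{\otimes r}$ composed with the antisymmetrizer. Since only one parity occurs, permutations of the tensor factors agree up to sign with automorphisms of $X^r\times Y^r$. These preserve $M(X^r\times Y^r)$, so $a_r$ is of class $M$. Now
$$\det(1+a^\dagger a)=1+\sum_{r\ge1}\operatorname{tr}(a_r^\dagger a_r).$$
By Proposition 2.3 this lies in $\mathcal T$, and its image under $\varphi$ is at least $1$. ∎

## 3. The Mukai pairing; proof of Theorem 2

Let $k$ be finite, and polarize $X$ and $Y$ over $k$. Put
$$\widetilde H(X)=\bigoplus_{j\equiv n\ (2)}H^j(X)\big((j-n)/2\big).$$
By (2.1), $w$ is a Galois equivariant involution of $\widetilde H(X)$. Its eigenspaces $H^\pm(X)$ are orthogonal for the Hodge form. Let $\pi_X^\pm$ be the projectors onto them, extended by zero on the other parity.

The map $\Phi$ preserves the Mukai pairing $\int e^{c_1/2}x^\vee y$, where $x^\vee=\sum(\sqrt{-1})^jx_j$. This is [15, Proposition 5.44], whose proof applies unchanged to $\ell$-adic cohomology. By (A), $\Phi$ commutes with multiplication by $e^{c_1}$, hence by $e^{c_1/2}$. So it preserves $\int x^\vee y$. On $\widetilde H$ this form is $(x,wy)$ times a constant depending only on $n$. Thus
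$$\Phi^\dagger w_Y\Phi=w_X\quad\text{on }\widetilde H(X).$$

Put $u=\pi_Y^-\Phi\pi_X^-$ and $a=\pi_Y^+\Phi\pi_X^-$. The last identity gives
$$u^\dagger u=\pi_X^-+a^\dagger a .$$
The map $a$ is of class $M$. By Corollary 2.4, $u$ is injective on $H^-(X)$. Exchanging $X$ and $Y$ shows that $u:H^-(X)\to H^-(Y)$ is an isomorphism of Galois modules.

Let $h_i$ be the class of $H^{n-2i}(X)(-i)$ in the Grothendieck group of Galois modules. The involution $w$ exchanges $H^j$ and $H^{2n-j}$. In degree $n$ it acts by $(-1)^i$ on the $i$-th Lefschetz summand, whose class is $h_i-h_{i+1}$. Therefore
$$[H^-(X)]=\sum_{i\ge1}h_i+\sum_{i\text{ odd}}(h_i-h_{i+1})=2(h_1+h_3+h_5+\cdots).$$
This proves Theorem 2. ∎

## 4. The second moment of the Betti numbers

We prove Theorem 3(a). By (C) we may suppose that the varieties and the equivalence are defined over $\mathbb F_q$. We then extend scalars to $k=\overline{\mathbb F}_q$, and put $W=W(k)$.

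The slopes $\lambda$ of $H^d_{\rm crys}(X)$ are the valuations of the eigenvalues of Frobenius on $H^d(X)$, where $q$ has valuation $1$ [18]. Sums over slopes are taken with multiplicity. Write $\lambda^*=\lambda-d/2$, and let $\{\lambda\}$ be the fractional part of $\lambda$. The latter depends only on $\lambda^*$ and the parity of $d$. By (A),

(4.1) every sum $\sum_d(-1)^d\sum_\lambda g(\lambda^*,\{\lambda\})$ is a derived invariant.

Also $\sum_\lambda\lambda^*=0$ in each degree, because the eigenvalues are permuted by $\alpha\mapsto q^d/\alpha$.

We recall three results on the de Rham–Witt complex.

(i) (Illusie–Raynaud [16].) The graded module $H^j(X,W\Omega^\bullet)$ has a finite filtration whose quotients are of two kinds. Those of the first kind are finitely generated over $W$, with $V$ topologically nilpotent. Those of the second kind are elementary dominoes, consisting of $k[[V]]$ in some degree $i$ and a module killed by $V$ in degree $i+1$. Let $T^{ij}$ be the number of dominoes starting in degree $i$. The space $H^j(W\Omega^i)_{\mathbb Q}$ is the part of $H^{i+j}_{\rm crys}$ with slopes in $[i,i+1)$, and $V$ has slopes $1-\{\lambda\}$ on it.

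(ii) (Crew [10].) Put $m^{ij}=\sum_\lambda\max(0,1-|\lambda-i|)$, summed over the slopes of $H^{i+j}_{\rm crys}$. Then
$$\chi(\Omega^i_X)=\sum_j(-1)^j\big(m^{ij}+T^{ij}-2T^{i-1,j+1}+T^{i-2,j+2}\big).$$

(iii) (Hesselholt [13], Blumberg–Mandell [8]; see [5].) The $W$-modules $\mathrm{TR}_m(X)$, with their operator $V$, are derived invariants. There is a spectral sequence $H^j(X,W\Omega^i)\Rightarrow\mathrm{TR}_{i-j}(X)$ compatible with $W$ and $V$.

LEMMA 4.1. *The integer $\tau(X)=\sum(-1)^{i+j}T^{ij}$ is a derived invariant.*

*Proof.* Let $A$ be a module over the twisted polynomial ring $W[V]$ whose $V$-power torsion is killed by a fixed power of $V$. Let $\bar A$ be the quotient by this torsion, and put $\nu(A)=\operatorname{length}(\bar A/V\bar A)$.

Suppose that $0\to A\to B\to C\to0$ is exact and that $\nu(A)$ and $\nu(C)$ are defined and finite. Let $A'=\ker(\bar B\to\bar C)$. The snake lemma gives $\nu(B)=\nu(A')+\nu(C)$. Since $V^NA'\subset\bar A\subset A'$ for some $N$, we have $\nu(A')=\nu(A)$. So $\nu$ is additive.

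Consider the $W[[V]]$-modules $A$ such that $V^NA$ is a finitely generated torsion module for some $N$. They have finite $\nu$, and their class is stable under subquotients because $W[[V]]$ is noetherian. They are $V$-adically separated, so $W[V]$-linear maps between them are $W[[V]]$-linear. By (i) this class contains the $H^j(W\Omega^i)$. It therefore contains every term of the spectral sequence (iii). Additivity and (i) give
$$\sum_m(-1)^m\nu(\mathrm{TR}_m(X))=\sum_{i,j}(-1)^{i+j}\nu\big(H^j(W\Omega^i)\big)=\tau(X)+\sum_d(-1)^d\sum_\lambda(1-\{\lambda\}).$$
The lemma follows from (iii) and (4.1). ∎

Riemann–Roch gives, in any characteristic, the identity of Libgober and Wood [20]:
$$\sum_i(-1)^i(i-n/2)^2\chi(\Omega^i_X)=\frac n{12}c_n+\frac16c_1c_{n-1}.$$
Substitute (ii) in the left side. The number $T^{ij}$ receives the coefficient $2(-1)^{i+j}$. A slope $\lambda$ in degree $d$ contributes
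$$(-1)^d\big((\lambda-n/2)^2+\{\lambda\}(1-\{\lambda\})\big).$$
Since $\lambda-n/2=\lambda^*+(d-n)/2$ and $\sum\lambda^*=0$ in each degree, we find
$$\frac14\sigma(X)-\frac16c_1c_{n-1}=\frac n{12}c_n-2\tau(X)-\sum_d(-1)^d\sum_\lambda\big(\lambda^{*2}+\{\lambda\}(1-\{\lambda\})\big).$$
The number $c_n$ is the Euler characteristic. So the right side is a derived invariant by (4.1) and Lemma 4.1. This proves Theorem 3(a). ∎

## 5. The number $c_1c_{n-1}$; proof of Theorem 1

For Theorem 3(b) we may assume, by (C), that $k=\overline{\mathbb F}_p$ with $p>n+1$. Put
$$\mathcal L=\omega_X^{\otimes p},\qquad P=\operatorname{Spec}_X\bigoplus_{j\ge0}\mathcal L^j .$$
The scheme $P$ is smooth of dimension $n+1$. The group $k^\times$ acts on it, with weight $j$ on $\mathcal L^j$.

LEMMA 5.1. *The cyclic homology $\mathrm{HC}_m(P/k)$ and the topological Hochschild homology $\mathrm{THH}_m(P)$, with their actions of $k^\times$, are derived invariants of $X$.*

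*Proof.* Let $G$ be a generator of $D^b(X)$. Let $A$ be the dg algebra $R\mathrm{End}(G)$, and let $N$ be the bimodule $R\mathrm{Hom}(G,G\otimes\mathcal L)$. The pullback of $G$ generates the perfect complexes on $P$. Its endomorphism algebra $\bigoplus_jR\mathrm{Hom}(G,G\otimes\mathcal L^j)$ is quasi-isomorphic, compatibly with weights, to the derived tensor algebra of $N$ over $A$.

Since $\mathcal K\otimes\omega_X\cong\mathcal K\otimes\omega_Y$, replacing $G$ by its image in $D^b(Y)$ changes neither $A$ nor $N$ up to quasi-isomorphism. Both theories are Morita invariant, and their values on the category of perfect complexes agree with those defined by Zariski descent ([19], [8]). ∎

Let $\mathcal D=(\Omega^\bullet_X\otimes\mathcal L^p,\nabla)$ be the de Rham complex of the canonical connection on the $p$-th power $\mathcal L^p$. By the Cartier isomorphism its cohomology sheaves are the $\Omega^j_X\otimes\mathcal L$. Let $\sigma^{\le i}$ and $\tau^{\le i}$ be the stupid and canonical truncations, and put
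$$a_m=\sum_{i\ge0}\dim H^{2i-m}(X,\sigma^{\le i}\mathcal D),\qquad
e_m=\sum_{i\ge0}\dim H^{2i-m}(X,\tau^{\le i}\mathcal D).$$
These numbers are finite, and vanish for $m\ll0$.

LEMMA 5.2. *The part of weight $p$ of $\mathrm{HC}_m(P/k)$ has dimension $a_m+a_{m-1}$. The part of weight $1$ of $\mathrm{THH}_m(P)$ has dimension $e_m+e_{m-1}$.*

*Proof.* The bundle $\mathcal L$ has local generators $t$ whose transition functions are $p$-th powers. So $dt/t$ is globally defined and closed, and the part of weight $p$ of $\Omega_P^\bullet$, pushed forward to $X$, is $\mathcal D\oplus\mathcal D[-1]$. Both truncations commute with this pushforward, because $P\to X$ is affine and the differential is linear over $p$-th powers.

Since $p>\dim P$, the map $f_0\otimes\cdots\otimes f_i\mapsto f_0\,df_1\cdots df_i/i!$, taken to be zero for $i>\dim P$, is defined. It is a quasi-isomorphism of mixed complexes by Hochschild–Kostant–Rosenberg. Hence
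$$\mathrm{HC}_m(P/k)=\bigoplus_iH^{2i-m}(P,\sigma^{\le i}\Omega^\bullet_P),$$
which gives the first assertion.

By Bhatt–Morrow–Scholze [6, §§8 and 9.4], THH of a smooth $k$-scheme has a functorial complete filtration with graded pieces $R\Gamma(\tau^{\le i}\Omega^\bullet)[2i]$. The Adams operation attached to $\gamma\in\mathbb Z_p^\times$ acts on the $i$-th piece by $\gamma^i$. The scalars $k$ act on these pieces through Frobenius, so weight $1$ in THH corresponds to weight $p$ in $\Omega^\bullet_P$.

A differential of the associated spectral sequence has the form
$$H^d(\tau^{\le i}\Omega^\bullet_P)\to H^{d+2s+1}(\tau^{\le i+s}\Omega^\bullet_P),\qquad s\ge1 .$$
The Adams operations force it to vanish unless $p-1$ divides $s$. In that case $2s+1>2n+1$, whereas the groups vanish outside degrees $0,\dots,2n+1$. So the spectral sequence degenerates, and the second assertion follows. ∎

By these two lemmas and induction on $m$, the numbers $a_m$ and $e_m$ are derived invariants.

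For any line bundle $\mathcal M$, Riemann–Roch gives
$$\sum_j(-1)^j\chi(\Omega^j\otimes\mathcal M)=c_n,\qquad
\sum_j(-1)^jj\,\chi(\Omega^j\otimes\mathcal M)=\frac n2c_n-c_1(\mathcal M)c_{n-1}.$$
The two truncations of $\mathcal D$ coincide for $i\ge n$. Hence $a_m=e_m$ for almost all $m$, and
$$\begin{aligned}
\sum_m(-1)^m(a_m-e_m)&=\sum_{i=0}^n\sum_{j\le i}(-1)^j\big(\chi(\Omega^j\otimes\mathcal L^p)-\chi(\Omega^j\otimes\mathcal L)\big)\\
&=(p-1)\,c_1(\mathcal L)\,c_{n-1}\;=\;-p(p-1)\,c_1c_{n-1}.
\end{aligned}$$
This is an equality of integers, and it proves Theorem 3(b). ∎

*Proof of Theorem 1.* By (C) we may assume that $k$ is finite. The numbers $b_1$ agree by (B), and the numbers $b_3$ by Theorem 2. By (A) and Poincaré duality, $b_5$ and $b_2+b_4$ agree as well.

We also have $c_1c_4(X)=c_1c_4(Y)$. If $p\ge7$ this is Theorem 3(b). If the canonical class of $X$ is numerically trivial, then $c_1(X)=0$ in cohomology. Since $\Phi$ commutes with multiplication by $c_1$, also $c_1(Y)=0$, and both numbers vanish.

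By Theorem 3(a), the number
$$\sigma=2(25-16b_1+9b_2-4b_3+b_4)$$
is then the same for $X$ and $Y$. So $9b_2+b_4$ agrees, and therefore $b_2$ and $b_4$ do. ∎

## 6. Relation to the conjectures of Orlov and Grothendieck

For fivefolds whose canonical class is not numerically trivial, the characteristics $2$, $3$ and $5$ remain open. They are excluded only by Lemma 5.2. Theorem 1 holds in those characteristics for any pair with $c_1c_4(X)=c_1c_4(Y)$.

Orlov's conjecture also predicts equal zeta functions over a finite field. For fivefolds, Corollary 1 and (A) reduce this to the characteristic polynomial of Frobenius on $H^2$. Theorem 1 determines only the degree of that polynomial.

For sixfolds, Theorem 2 shows that $b_4$ is a derived invariant. In characteristic $0$ or $p>7$, Theorem 3 then shows the same for $b_3-2b_2$. In those characteristics the invariance of all Betti numbers of sixfolds is thus equivalent to that of $b_2$.

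Finally, applied to a primitive algebraic class, Proposition 2.3 gives the inequality of Grothendieck's Hodge standard conjecture in its non-strict form. It does not exclude a nonzero class of norm zero, so it does not prove that homological and numerical equivalence coincide.
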